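\documentclass[a4paper,12pt]{amsart}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\db}{\mathrm{D}^{\mathrm b}}
\newcommand{\dqc}{\mathrm{D}_{\mathrm{qc}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\res}[1]{^{\langle #1\rangle}}
\newcommand{\reso}[1]{^{\langle #1\rangle\circ}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\TT}{\mathbb{T}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\blow}{Bl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ext}{Ext}
\DeclareMathOperator{\picard}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
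\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thrm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{example}[prop]{Example}

\title[Resolutions of Symmetric Products]{Semi-orthogonal Decompositions for Resolutions of Symmetric Products in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth quasi-projective complex variety of dimension $d\geq 3$. For every $n$, a projective resolution $X\res{n}$ of the symmetric product $X^{(n)}$ is constructed whose derived category contains the equivariant category $\db_{S_n}(X^n)$. This gives a derived McKay embedding for any number of points in any such dimension. The embedding is part of a full semi-orthogonal decomposition. All other components are equivariant derived categories of smaller powers of $X$ under Young subgroups, and their multiplicities obey a product formula of G\"ottsche type. The resolutions are built by an induction that only ever meets cyclic quotient singularities. Consequences for Hilbert schemes, exceptional collections and generalized Kummer varieties are given in the last section.
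\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth quasi-projective complex variety of dimension $d$. Two natural spaces lie over the symmetric product $X^{(n)}=X^n/S_n$. One is the orbifold $[X^n/S_n]$, which is always smooth. The other is the Hilbert scheme $X^{[n]}$, which is smooth exactly when $d\leq 2$ or $n\leq 3$.

For curves, their derived categories were compared by Polishchuk and Van den Bergh \cite{PVdB}. For surfaces, the theorems of Bridgeland--King--Reid \cite{BKR} and Haiman \cite{Haiman} give
\begin{align}\label{surface}
\db(X^{[n]})\cong \db_{S_n}(X^n).
\end{align}
For two points and $d\geq 2$, Krug, Ploog and Sosna \cite[Thm.\ 4.1(ii)]{KPS} proved
\begin{align}\label{twopoints}
\db(X^{[2]})=\bigl\langle (d-2)\cdot\db(X),\ \db_{S_2}(X^2)\bigr\rangle .
\end{align}
For three points on a projective $X$, Nikolov \cite{Nikolov} found $\binom{d-3}{2}$ semi-orthogonal copies of $\db(X)$ in $\db(X^{[3]})$ when $d\geq 5$. He proposed a full decomposition with components
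\begin{align}\label{threepoints}
\db_{S_3}(X^3),\qquad (d-2)\cdot\db(X^2),\qquad \Bigl(\tbinom d2-1\Bigr)\cdot \db(X).
\end{align}

For $d\geq 3$ and $n\geq 4$, the Hilbert scheme is no longer a resolution of $X^{(n)}$, and for large $n$ it is reducible \cite{Iarrobino}. No crepant resolution can take its place, since $X^{(n)}$ is $\mathbb Q$-factorial and terminal. Still, the two questions behind (\ref{surface})--(\ref{threepoints}) make sense for all $n$ and $d$. Does $X^{(n)}$ have a resolution whose derived category contains $\db_{S_n}(X^n)$? This is predicted by the DK-hypothesis, see the introduction of \cite{KPS}. If so, can the complement be built from smaller powers of $X$? This paper answers both questions affirmatively.

\subsection*{Structure of the paper}

After the preliminaries of Section \ref{secprelim}, Section \ref{seccyclic} decomposes the derived categories of resolutions of cyclic quotient singularities. Section \ref{secspaces} constructs the spaces to which this is applied. They share two basic properties with Hilbert schemes.

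\begin{thrm}[Prop.\ \ref{construction} below]\label{introspaces}
Let $d\geq 3$. There are projective resolutions of singularities $\rho\colon X\res n\to X^{(n)}$, with $X\res n=X^{[n]}$ for $n\leq 2$, which are compatible with \'etale maps and factorizable: over sums of disjoint cycles of degrees $n_1$ and $n_2$, the variety $X\res{n_1+n_2}$ is \'etale locally $X\res{n_1}\times X\res{n_2}$.
\end{thrm}

The main result is proved in Section \ref{secfunctors}.

\begin{thrm}[Thm.\ \ref{main} below]\label{intromain}
Let $d\geq 3$. There are non-negative integers $\Omega_1=1$, $\Omega_2=d-2$, $\Omega_3,\Omega_4,\dots$ such that, for every smooth quasi-projective variety $X$ of dimension $d$ and every $n$, there is an $X^{(n)}$-linear semi-orthogonal decomposition
\begin{align}\label{mainformula}
\db(X\res n)=\Bigl\langle\, \db_{S_a}\bigl(X^{|a|}\bigr)\ :\ \textstyle\sum_{m,j} m\,a_{m,j}=n \Bigr\rangle .
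\end{align}
Here $a=(a_{m,j})_{m\geq 1,\,1\leq j\leq\Omega_m}$ runs, in a suitable order, through tuples of non-negative integers, $|a|=\sum a_{m,j}$ and $S_a=\prod S_{a_{m,j}}$. In particular, there is a fully faithful $X^{(n)}$-linear functor
\[
\db_{S_n}(X^n)\hookrightarrow\db(X\res n).
\]
It preserves the structure sheaf and is the identity over the locus of $n$ distinct points.
\end{thrm}

Writing $\mathrm{Sym}^k\db(X)=\db_{S_k}(X^k)$, the components in (\ref{mainformula}) are the terms of the coefficient of $q^n$ in
\[
\prod_{m\geq 1}\Bigl(\sum_{k\geq 0}\mathrm{Sym}^k\db(X)\,q^{mk}\Bigr)^{\Omega_m}.
\]
The equivalence (\ref{surface}), which lifts G\"ottsche's formula \cite{Goettsche}, has the same form with $\Omega_m=0$ for $m\geq2$. For $n=2$ one recovers (\ref{twopoints}). Section \ref{secapplications} draws the following consequences.

\begin{thrm}[Cor.\ \ref{corhilb} \& Prop.\ \ref{kummer} below]
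Let $d\geq 3$ and let $n$ be arbitrary.
\begin{enumerate}
\item The smoothable component of $X^{[n]}$ has a resolution whose derived category contains $\db_{S_n}(X^n)$ as a semi-orthogonal component.
\item If $X$ is projective and has a full exceptional collection, then so does $X\res n$.
\item Let $A$ be an abelian variety of dimension $d$ and let $A^n_0$ be the kernel of the sum $A^n\to A$. Then $A^n_0/S_n$ has a projective resolution with a decomposition analogous to (\ref{mainformula}), one component being $\db_{S_n}(A^n_0)$.
\end{enumerate}
\end{thrm}

The idea is as follows. By factorization, the resolutions for fewer than $n$ points determine $X\res n$ away from the small diagonal, together with its decomposition. Both extend over the blow-up of the small diagonal, at the price of creating \emph{cyclic} stabilizers. These permute clusters of points freely, which forces their ages to be at least one. Resolving them therefore enlarges the derived category. A second induction, over fixed loci of dilations, shows that all new components are copies of $\db(X)$.

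The varieties $X\res n$ and the numbers $\Omega_m$ depend on the choice of a functorial resolution algorithm. No modular description of the former and no closed formula for the latter is claimed. Also, $X\res 3$ differs from $X^{[3]}$, since it has divisors over the small diagonal. Its components are those of (\ref{threepoints}) with $\Omega_3$ as the last multiplicity, but Theorem \ref{intromain} says nothing about (\ref{threepoints}) itself.

Several ideas come from earlier work. Rescaling colliding points goes back to Fulton and MacPherson \cite{FM}. It was used by Ulyanov \cite{Ulyanov} to make the stabilizers of $S_n$ abelian, and by Nesterov \cite{Nesterov} for an enumerative wall-crossing of Hilbert schemes. Here it is organized by Connes' tangent groupoid \cite{Connes}. Factorization is meant in the sense of Beilinson and Drinfeld \cite{BD}. The derived McKay correspondence for abelian quotient singularities is due to Kawamata \cite{Kaw16}. Section \ref{seccyclic} follows his toric strategy \cite{Kaw06}, in the form given to it by Ballard, Favero and Katzarkov \cite{BFK}, and globalizes it with a relative Cox ring as in \cite{AQ,Wlo}.

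\subsection*{Notations and conventions}

All stacks are algebraic and of finite type over $\mathbb C$. Throughout, $d\geq 3$, $V=\mathbb C^d$ and $G=\GL(V)$. Projective spaces parametrize lines. Many constructions take place over a smooth base stack $B$. Stabilizers, coarse spaces, resolutions and local coordinates are then understood after base change to a smooth atlas of $B$.

The \emph{age} of a linear map with eigenvalues $e^{2\pi i\theta_j}$, $0\leq\theta_j<1$, is $\sum\theta_j$. A variety $Z$ with quotient singularities is the coarse space of a unique smooth separated Deligne--Mumford stack $Z^{\can}$ without stabilizers in codimension $\leq 1$, its \emph{canonical stack} \cite[Sect.\ 4.1]{FMN}. A smooth separated Deligne--Mumford stack satisfies the \emph{Reid--Tai condition} if every non-trivial element of every stabilizer has age $\geq1$ on the tangent space. It is then the canonical stack of its coarse space, and the latter has canonical singularities \cite[Sect.\ 4]{Reid}.

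A functorial resolution of singularities is fixed once and for all \cite[Thm.\ 3.36]{Kollar}. It is a sequence of blow-ups, is an isomorphism over the smooth locus, and commutes with smooth morphisms. In particular, actions of algebraic groups lift to it.

\section{Preliminaries}\label{secprelim}

\subsection{Semi-orthogonal decompositions over a base}

An \emph{orbifold over} a stack $S$ is a smooth stack $Y$ with a proper morphism $Y\to S$ of Deligne--Mumford type. It may be empty or disconnected, and it may have generic stabilizers. A \emph{kernel} $\Phi\colon Y'\rightsquigarrow Y$ over $S$ is an object of $\dqc$ of the derived fibre product of $Y'$ and $Y$ over $S$. Over an affine scheme $U$, kernels are the same as colimit preserving $\dqc(U)$-linear functors between the enhanced categories $\dqc(Y')$ and $\dqc(Y)$ \cite[Thm.\ 1.2]{BFN}.

\begin{defi}
A kernel $Y'\rightsquigarrow Y$ over $S$ is an \emph{embedding} if, for every affine scheme $U$ smooth over $S$, it induces a fully faithful functor $\db(Y'_U)\to\db(Y_U)$. A \emph{decomposition of $Y$ over $S$} is a finite sequence of embeddings $\Phi_i\colon Y_i\rightsquigarrow Y$ whose images form a semi-orthogonal decomposition of $\db(Y_U)$ for every such $U$. The $Y_i$ are its \emph{pieces}.
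\end{defi}

The next lemma is standard, cf.\ \cite{AE,BS}.

\begin{lemma}\label{formal}
\begin{enumerate}
\item Being an embedding or a decomposition can be checked on a smooth cover of $S$. It is preserved by any base change that is Tor-independent of the orbifolds involved and keeps them smooth.
\item A piece may be replaced by the pieces of a decomposition of it. If $S\to S'$ is proper of Deligne--Mumford type, a decomposition over $S$ is one over $S'$. If $S$ is a variety, it gives an $S$-linear semi-orthogonal decomposition of $\db(Y)$.
\item Let $(\Phi_i)$ and $(\Phi'_j)$ be decompositions over $S$ and $S'$, where $S,S'$ are flat and all orbifolds are smooth over a smooth stack $B$. Then the $\Phi_i\boxtimes\Phi'_j$ are embeddings over $S\times_BS'$ whose images generate. There are no morphisms from the image with index $(i,j)$ to the one with index $(i',j')$ if $i>i'$ or $j>j'$.
\item Embeddings satisfy smooth descent on $S$, the cocycle condition being required only in the derived category.
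\end{enumerate}
\end{lemma}

\begin{proof}
Over a separated scheme, $\dqc(Y)$ is compactly generated and its compact objects form $\db(Y)$ \cite{HR}. Preservation of perfect complexes is local on the base and stable under base change, because pullbacks of perfect complexes along an affine morphism generate. A kernel $\Phi$ with this property has a linear, colimit preserving right adjoint $\Phi^R$, which is again a kernel. The adjunction is preserved by base change and external products.

Now $\Phi$ is an embedding if and only if the cone of $\id\to\Phi^R\Phi$ vanishes. Semi-orthogonality means $\Phi_j^R\Phi_i=0$ for $j>i$. Given these, generation means that the composition of the cones of the counits $\Phi_i\Phi_i^R\to\id$ vanishes. Each condition is the vanishing of a kernel, and (1)--(3) follow.

Kernels satisfy descent as objects of $\infty$-categories. For an embedding, adjunction gives
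\begin{align}\label{selfext}
\ext^i(\Phi,\Phi)\cong\ext^i(\cO_\Delta,\cO_\Delta),
\end{align}
where $\cO_\Delta$ is the identity kernel of $Y'$. This vanishes for $i<0$, since $\cO_\Delta$ is a sheaf. So there are no higher coherence conditions, which proves (4).
\end{proof}

By (1), Orlov's formulas for projective bundles and blow-ups \cite{Orlov} give decompositions for stacks as well. A \emph{$G$-equivariant full exceptional collection} on a smooth proper Deligne--Mumford stack $\cP$ with a $G$-action is a decomposition of $[\cP/G]$ over $BG$ all of whose pieces are $BG$.

\subsection{Variation of GIT quotients for tori}

Let a torus $T$ act faithfully on a smooth connected $M$, with good quotient $M\to Z$, all over $B$. Put $\cM=[M/T]$ and let $K$ be its canonical class. For $L\in\picard(\cM)_{\mathbb Q}$, let $\cM(L)\subseteq\cM$ be the semistable locus relative to $Z$. Call $L$ \emph{generic} if all stabilizers on $\cM(L)$ are finite. Then $\cM(L)$ is an orbifold over $Z$ and does not change under small perturbations of $L$.

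Locally over $Z$, the sections of a line bundle $L$ on $\cM$ are the functions on $M$ of some degree $\chi$. At a fixed point of a one-parameter subgroup $\lambda$, the \emph{weight} of $L$ is $\langle\lambda,L\rangle=\langle\lambda,\chi\rangle$. In homogeneous local coordinates, $K$ corresponds to minus the sum of their degrees.

\begin{lemma}\label{vgit}
Suppose that $L$ is generic and that $L_0+cK$ is generic for $c\gg0$. Then for $c\gg0$, the orbifold $\cM(L)$ has a decomposition over $Z$ with the following pieces.
\begin{enumerate}
\item One copy of $\cM(L_0+cK)$. If it is non-empty, its embedding preserves the structure sheaf and is the identity over any open subset of $Z$ over which $T$ acts freely.
\item Stacks $\cM''(L'')$ with $L''$ generic. Here $\cM''=[M''/T'']$, where $M''$ is a component of the fixed locus of a non-trivial one-parameter subgroup and $T''$ is the quotient of $T$ acting faithfully on it.
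\end{enumerate}
\end{lemma}

\begin{proof}
Finitely many non-trivial subtori $T_0$ occur as identity components of stabilizers, and their fixed loci have finitely many components $M''$. A point of $M''$ can be semistable only for classes on which $T_0$ has weight zero along $M''$. Choose $c$ so large that, for each such pair with $T_0=\lambda$ one-dimensional, $\langle\lambda,L_0+cK-L\rangle$ has the sign of $\langle\lambda,K\rangle$ whenever the latter is non-zero. Join $L$ to $L_0+cK$ by a segment, and translate it by a small general rational character. Along the new segment, semistable points have stabilizers of dimension $\leq1$, and all but finitely many classes are generic.

Let $L''$ be one of the remaining classes. The $L''$-semistable parts of the $M''$ are closed and disjoint in the semistable locus, so they have disjoint images in the GIT quotient. Away from these images nothing changes at $L''$. Near each of them there is an elementary wall-crossing. Orient $\lambda$ so that its weight increases along the segment. Let $\eta_+$ and $\eta_-$ be the absolute values of the sums of the positive, respectively negative, $\lambda$-degrees of normal coordinates to $M''$. The choice of $c$ gives
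\[
\eta_--\eta_+=\langle\lambda,K\rangle\geq0 .
\]
Before the wall one removes the common zeros of the functions of negative degree, and after the wall those of the functions of positive degree.

The window theorem (\cite[Thm.\ 3.5.2]{BFK}, see also \cite{HL}) states the following. Restriction identifies the derived category before the wall with the \emph{window} of complexes on $\cM(L'')$ whose $\lambda$-weights along $M''$ lie in any given interval of $\eta_-$ integers. The same holds after the wall with $\eta_+$. For nested intervals with a common endpoint, the larger window decomposes into the smaller one and $\eta_--\eta_+$ copies of $\db([(M'')^{ss}/(T/\lambda)])$, embedded through the attracting locus.

The latter category is a direct sum of copies of $\db(\cM''(L''))$, because all characters of the finite kernel of $T/\lambda\to T''$ extend to $T/\lambda$. All these functors are linear over $Z$ and commute with smooth base change, so they define kernels over $Z$. Crossing the walls in turn gives the decomposition. If the last quotient is non-empty, then $\eta_+>0$ at every wall. Choosing the smaller intervals to contain $0$ then gives (1).
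\end{proof}

\subsection{Symmetric products and factorization}

A \emph{family} is a smooth surjective morphism $X\to B$ of relative dimension $d$ with connected fibres, where $B$ is a smooth connected stack. It is required to be a quasi-projective morphism of schemes smooth-locally on $B$. Powers and symmetric products are formed over $B$. For an object over $X^{(n)}$, a superscript $\circ$ denotes its restriction to the complement of the small diagonal.

Let $\mathbf m=(m_i)_{i\in I}$ be a finite tuple of non-negative integers with sum $m$. Let $U_{\mathbf m}\subseteq\prod X^{(m_i)}$ be the open locus of tuples of pairwise disjoint cycles. Addition of cycles is an \'etale map $U_{\mathbf m}\to X^{(m)}$.

\begin{defi}
Let $E_m$, $m\leq n$, be objects over $X^{(m)}$ (stacks, divisors on them, or kernels between them), where $E_0$ is the unit for the external product. The system is \emph{factorizable} if it comes with isomorphisms
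\[
E_m|_{U_{\mathbf m}}\cong(\boxtimes_i E_{m_i})|_{U_{\mathbf m}}
\]
that are the identity for $|I|=1$ and are transitive. The latter means that, for every map $I\to J$, the isomorphism for $\mathbf m$ is the one for the tuple of sums over the fibres, followed by the product of those for the individual fibres.
\end{defi}

\begin{lemma}\label{gluing}
A factorizable system in degrees $<n$ defines a descent datum on the \'etale cover of $X^{(n)\circ}$ by the $U_{\mathbf n}$ with all $n_i<n$. If it descends to an object $E_n^\circ$, then any extension $E_n$ of $E_n^\circ$ to $X^{(n)}$ extends the factorizable system to degree $n$.
\end{lemma}

\begin{proof}
On $U_{\mathbf n}$ take $\boxtimes E_{n_i}$. Passing to common refinements identifies $U_{\mathbf n}\times_{X^{(n)}}U_{\mathbf n'}$ with the disjoint union of the $U_{(m_{ij})}$, over all matrices with row sums $\mathbf n$ and column sums $\mathbf n'$. There both objects are identified with $\boxtimes E_{m_{ij}}$. On triple products, transitivity shows that all these identifications factor through $\boxtimes E_{m_{ijk}}$. This is the cocycle condition. The factorization isomorphisms for $E_n$ are those provided by descent, and their transitivity is their compatibility with the descent datum.
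\end{proof}

\section{Resolutions of cyclic quotient singularities}\label{seccyclic}

Let $P$ be connected, and smooth and representable over $B$. Let $\Gm$ act on $P$ over $B$, properly and freely in codimension one. Put $\cZ=[P/\Gm]$, assume that the coarse space $Z=P/\Gm$ is a scheme locally over $B$, and let $Y\to Z$ be the functorial resolution. It is an isomorphism over the open set $Z^{\fr}$ of free orbits. Let $\mu$ be a finite cyclic group, possibly trivial, that acts on $P$ over $B$ and commutes with $\Gm$.

\begin{defi}
A \emph{stratum} is a subspace $Z'=P'/\Gm$, where $P'$ is a connected component of $P^\Gamma$ for a subgroup $\Gamma\subseteq\mu\times\Gm$ that surjects onto $\mu$. Write $\cZ'$ for the quotient stack of $P'$ by the quotient of $\Gm$ acting faithfully on it. The stratum is \emph{principal} if it meets $Z^{\fr}$.
\end{defi}

The principal strata are the closures of the components of $(Z^{\fr})^\mu$. They therefore correspond to the components of $Y^\mu$ that meet $Z^{\fr}$. If $\mu$ is trivial, the only principal stratum is $Z$.

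\begin{thrm}\label{cyclic}
Suppose that all strata have canonical singularities, and that $\cZ'=(Z')^{\can}$ for the non-principal ones. Then $Y^\mu$ has a decomposition over $Z^\mu$ whose pieces are canonical stacks of strata. Each principal stratum occurs exactly once. It is embedded into the corresponding component of $Y^\mu$ by a kernel that preserves the structure sheaf and is the identity over $Z^{\fr}$.
\end{thrm}

\subsection{The Cox space}

Write $\cO_P=\bigoplus_{j\in\mathbb Z}\cO_j$ as a graded algebra on $Z$. By Luna's slice theorem, $P\to Z$ is modelled, \'etale locally at each point of $Z$, on
\[
\spec\mathbb C[x_1,\dots,x_p,z^{\pm1}]\longrightarrow\mathbb A^p/\mu_s
\]
at the origin. Here the $x_i$ are homogeneous and $\deg z=s$. Call this a \emph{chart}. At points of $Z^\mu$, apply the slice theorem to $\mu\times\Gm$, so that $\mu$ also scales the variables.

An exceptional prime divisor $E$ of $Y\to Z$ defines a $\mathbb Q$-valued valuation on homogeneous functions. Namely, $v_E(f)=\frac1k\ord_E(f^k/g)$, where $g$ is a local unit of degree $k\deg f$. The \emph{type} of $E$ is the function
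\[
j\longmapsto\min\{v_E(f):f\in\cO_j\},
\]
where $\cO_j$ is localized at the generic point of the image of $E$. Let $(w_e)_{e\in\mathcal E}$ be the finitely many distinct types. Each $w_e$ is non-negative, subadditive and periodic, so its zero set is a subgroup $s_e\mathbb Z\neq0$. Moreover $w_e(j)\equiv jw_e(1)\bmod\mathbb Z$.

\begin{lemma}\label{types}
In a chart, $Y$ is pulled back from a toric resolution of $\mathbb A^p/\mu_s$. If an exceptional divisor $E$ of that resolution has type $w_e$, then $v_E(x_i)=w_e(\deg x_i)$ for all $i$. In particular, different exceptional toric divisors have different types.
\end{lemma}

\begin{proof}
The torus action lifts to the functorial resolution of $\mathbb A^p/\mu_s$. So this resolution is toric and $v_E$ is a monomial valuation. It remains to show $v_E(x_i)\leq v_E(f)$ for every monomial $f$ with $\deg f=\deg x_i$. This is clear if $x_i$ divides $f$. Otherwise $x_i\mapsto x_i+cf$ defines an action of $\mathbb G_a$. It lifts to the resolution and preserves $E$, because $\mathbb G_a$ is connected. Hence $v_E(x_i)=v_E(x_i+f)=\min\{v_E(x_i),v_E(f)\}$.
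\end{proof}

Let $T$ be the torus with character lattice
\[
\Lambda=\{(j,c)\in\mathbb Z\times\mathbb Q^{\mathcal E}: c_e+w_e(j)\in\mathbb Z\text{ for all }e\}.
\]
With formal variables $u_e$, let $M$ be the relative spectrum over $Z$ of the $\Lambda$-graded algebra
\[
\bigoplus_{(j,c)\in\Lambda}\bigl\{f\in\cO_j: v_E(f)+c_e\geq0\text{ for all $e$ and all $E$ of type }w_e\bigr\}\cdot\prod_e u_e^{c_e}.
\]
The group $\mu$ acts on $M$ through the coefficients $f$ and commutes with $T$. For homogeneous $f$, put $f'=f\prod_e u_e^{-w_e(\deg f)}$. By Lemma \ref{types}, the algebra is modelled in a chart on
\begin{align}\label{coxchart}
\mathbb C\bigl[x_1',\dots,x_p',(z')^{\pm1},u_e\ (e\in\mathcal E)\bigr],
\end{align}
with $u_e$ inverted if the type $w_e$ does not occur in the chart.

So $M$ is smooth and connected, with good quotient $Z$. Setting the invertible variables equal to $1$ identifies $\cM=[M/T]$ in the chart with the quotient stack in Cox's presentation \cite{Cox} of the toric resolution. It follows that $Y=\cM(L)$, where $L$ is the class of a relatively ample exceptional divisor, and that $\cM=Y=Z$ over $Z^{\fr}$.

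The projection $(j,c)\mapsto j$ embeds $\Gm$ into $T$ as the subgroup fixing all $u_e$. Let $\lambda_e$ be the rational cocharacter $(j,c)\mapsto c_e$. In a chart where $w_e$ occurs, it gives degree $1$ to $u_e$, degree $-w_e(\deg x_i)\leq0$ to $x_i'$, and degree $0$ to the other variables.

\subsection{Decomposition of the fixed loci}

Call $M'\subseteq M$ \emph{admissible} if it is a connected component of $M^H$ for a closed subgroup $H\subseteq\mu\times T$ that surjects onto $\mu$. Let $\cM'$ be its quotient stack by the quotient of $T$ acting faithfully on it, and let $Z'\subseteq Z$ be its image.

Let $J$ be the set of $e$ such that $H$ acts non-trivially on $u_e$. In a chart meeting $M^H$, all types in $J$ occur and $H$ fixes $z'$. There $M^H$ is cut out by the $u_e$ with $e\in J$ and by the $x_i'$ with $i$ in some set $I$. Put
\[
\bar I=I\cup\{i: w_e(\deg x_i)>0\text{ for some }e\in J\}.
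\]

\begin{lemma}\label{image}
The image $Z'$ is a stratum. In a chart it is given by $x_i=0$ for $i\in\bar I$.
\end{lemma}

\begin{proof}
Express a monomial of degree zero in the $x_i$ and $z$ through the variables (\ref{coxchart}). It vanishes on $M^H$ exactly when it involves some $x_i$ with $i\in\bar I$. This describes the image of $M^H$ in the chart.

Let $T_J\subseteq T$ be the subtorus spanned by the $\lambda_e$, $e\in J$, and put $\Gamma_0=HT_J\cap(\mu\times\Gm)$. Since $T_J$ rescales the $u_e$, $e\in J$, arbitrarily and fixes the others, $HT_J=\Gamma_0T_J$. Let $\Gamma$ be generated by $\Gamma_0$ and the subgroups $\mu_{s_e}\subseteq\Gm$, $e\in J$. Then $\Gamma$ surjects onto $\mu$, fixes $z$, and fixes $x_i$ exactly when $i\notin\bar I$. So the image of $M^H$ is open and closed in $P^\Gamma/\Gm$. Finally, the components of $M^H$ have disjoint closed images.
\end{proof}

\begin{lemma}\label{lastchamber}
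Under the assumptions of Theorem \ref{cyclic}, there is a class $L_0$ on $\cM'$ such that $\cM'(L_0+cK)$ is either empty for all $c>0$, or equal to $(Z')^{\can}$ for all $c>0$. The second case holds if $Z'$ is principal.
\end{lemma}

\begin{proof}
Suppose first that in some chart, some $\lambda_e$ whose type occurs there acts non-trivially on $M'$, with all non-zero degrees of the same sign. Its weight on $K$ then has the opposite sign, so no positive multiple of $K$ has a non-zero section in the chart. As $M'$ is irreducible, $\cM'(cK)$ is empty, and $L_0=0$ works. This cannot happen for principal $Z'$, because every point over $Z^{\fr}$ is semistable.

Otherwise, in every chart, $\bar I=I$ and the vector $(w_e(\deg x_i))_{i\notin I}$ is non-zero for each occurring type $e\notin J$. The open substack of $\cM'$ where $u_e\neq0$ for all $e\notin J$ is then $\cZ'$, as one sees by setting these variables equal to $1$. So $\pi\colon\cM'\to Z'$ is birational. In a chart it is a toric morphism to the affine toric variety of a simplicial cone $\sigma$. Each coordinate divisor $D_b$ of $\cM'$ corresponds to a \emph{non-zero} lattice vector $b\in\sigma$.

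Let $h$ be the linear form with value $1$ on the primitive generators of $\sigma$. Then
\begin{align}\label{discrepancy}
K-\pi^*K_{Z'}=\sum_b\bigl(h(b)-1\bigr)D_b .
\end{align}
This divisor is effective, since $Z'$ has canonical singularities.

There is an open substack $\mathcal U\subseteq\cM'$ that maps isomorphically onto an open subset of $Z'$ whose complement has codimension $\geq2$. For non-principal $Z'$, take the locus of trivial stabilizers in $\cZ'$. For principal $Z'$, take the locus where the proper birational morphism $Y\cap\cM'\to Z'$ is an isomorphism. Let $D$ be the sum of the prime divisors of $\cM'$ that miss $\mathcal U$, and put $L_0=\cO(D)$.

The divisor (\ref{discrepancy}) is supported in $D$. Hence $L_0+cK$ is, up to a pullback from $Z'$, an effective $\mathbb Q$-divisor with support exactly $D$. Since $Z'$ is normal, every section of a multiple of this divisor is the tautological section times a function on $Z'$. Therefore $\cM'(L_0+cK)=\cM'\setminus D$.

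In a sufficiently small chart the coordinate divisors are irreducible. Some of them make up $D$, because $\pi$ is an isomorphism over the open torus. The others meet $\mathcal U$, so they correspond bijectively to the rays of $\sigma$, and their vectors are the primitive generators. Thus $\cM'\setminus D$ is the canonical stack of $Z'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cyclic}]
Let $M'$ be admissible and let $L$ be a generic class on $\cM'$. Components of fixed loci of one-parameter subgroups in $M'$ are again admissible. So Lemmas \ref{vgit}, \ref{image} and \ref{lastchamber}, with induction on $\dim M'$, give a decomposition of $\cM'(L)$ over $Z'$ into canonical stacks of strata. The pieces in Lemma \ref{vgit}(2) do not meet $Z^{\fr}$. Hence a principal stratum occurs only if $Z'$ is principal, and then only as the piece in Lemma \ref{vgit}(1).

Now let $F$ be a component of $Y^\mu$. Its preimage in $M$ is a $T$-torsor over $F$, on which $\mu$ acts through a homomorphism $\phi\colon\mu\to T$. Thus $F=\cM'(L)$ for a component $M'$ of the fixed locus of $\{(\zeta,\phi(\zeta)^{-1}):\zeta\in\mu\}$, and the previous paragraph applies.
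\end{proof}

\section{The varieties \texorpdfstring{$X\res n$}{X<n>}}\label{secspaces}

\subsection{A family that blows up the small diagonals}

Let $X\to B$ be a family and let $\mathcal I$ be the ideal of the small diagonal $\Delta\subseteq X^k$. Consider the deformation to the normal cone
\[
\TT_k=\spec_{X^k}\bigoplus_{j\in\mathbb Z}\mathcal I^jt^{-j},\qquad \mathcal I^j=\cO\text{ for }j\leq0,
\]
with its $\Gm$-action. If $x$ is a system of \'etale coordinates on $X$ over $B$, then $x_1$, $t$ and $(x_i-x_1)/t$ are coordinates on $\TT_k$ near $t=0$. In particular $\TT_1=X\times\mathbb A^1$ and $\TT_k=\TT_2\times_{\TT_1}\dots\times_{\TT_1}\TT_2$.

So the $\TT_k$ form the nerve of a smooth $\Gm$-equivariant groupoid $\TT_2\rightrightarrows\TT_1$, the tangent groupoid. It is the groupoid of pairs of points for $t\neq0$ and the vector group $T_{X/B}$ for $t=0$. Put
\[
\fX=[\TT_1/\Gm]\ \longrightarrow\ \fB=\bigl[[\TT_1/\TT_2]/\Gm\bigr].
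\]
This is again a family, since its pullback to $\TT_1$ is $\TT_2\to\TT_1$. Over $\{t\neq0\}$ it is the original family $X\to B$. Over $\{t=0\}$ it is the tangent bundle $T_{X/B}\to X$, taken modulo translations and dilations.

Its powers are $\fX^k=[\TT_k/\Gm]$, with small diagonal cut out by $\mathcal It^{-1}$. Let $\TT_k^\circ$ be the complement of this locus. For $k\geq2$ one obtains
\begin{align}\label{blowup}
\fX^k\setminus\Delta=[\TT_k^\circ/\Gm]=\blow_\Delta X^k,\qquad \fX^{(k)\circ}=\bigl[(\TT_k^\circ/S_k)/\Gm\bigr].
\end{align}
The last stack is proper over $X^{(k)}$, with coarse space $(\blow_\Delta X^k)/S_k$. Its part over $X^{(k)\circ}$ is $\{t\neq0\}=X^{(k)\circ}$.

\subsection{The construction}

\begin{prop}[Thm.\ \ref{introspaces}]\label{construction}
For every family $X\to B$ there are projective morphisms $\rho\colon X\res n\to X^{(n)}$, isomorphisms over the reduced cycles, with $X\res n$ connected and smooth over $B$, and with the following properties.
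\begin{enumerate}
\item They form a factorizable system, and $X\res n=X^{[n]}$ for $n\leq2$.
\item They commute with base change of families.
\item For an \'etale map $X'\to X$ of families over $B$, the pullback of $X\res n$ agrees with $(X')\res n$ over the open set of cycles whose support maps injectively to $X$.
\end{enumerate}
\end{prop}

All the identifications extend the obvious ones over reduced cycles. So they are unique and automatically compatible with each other.

\begin{proof}
The proof is by induction on $n$, for all families at once. The induction hypothesis includes the existence, for each family, of a factorizable system of $\rho$-ample $\mathbb Q$-divisors. For $n\leq2$ take the relative Hilbert schemes, using the negative of the exceptional divisor on $X^{[2]}=(\blow_\Delta X^2)/S_2$.

Let $n\geq3$. For every family, Lemma \ref{gluing} gives $X\reso n\to X^{(n)\circ}$ with a relatively ample $\mathbb Q$-divisor. It is smooth over $B$ and satisfies (2) and (3). Apply this to $\fX\to\fB$ and put
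\[
\cZ_n=\fX\reso n .
\]
By (\ref{blowup}), $\cZ_n=[P_n/\Gm]$, where $P_n$ is smooth and is projective over $\TT_n^\circ/S_n$. So $\Gm$ acts properly, and the coarse space $Z_n$ is projective over $(\blow_\Delta X^n)/S_n$. Over $X^{(n)\circ}$ it is the smooth space $X\reso n$. \emph{Define $X\res n$ to be the functorial resolution of $Z_n$.}

It extends $X\reso n$, so (1) holds by Lemma \ref{gluing}. Use on $X$ the system of divisors restricted from $\fX$. The glued divisor on $Z_n$ becomes ample over $X^{(n)}$ after subtracting a large multiple of $\{t=0\}$. Its pullback to $X\res n$ becomes $\rho$-ample after adding a small exceptional $\mathbb Q$-divisor. Both corrections lie over the small diagonal, so the system of divisors extends as well.

A base change or an \'etale map of families induces a map $\fX'\to\fX$ over $\fB'\to\fB$, which is an \'etale map followed by a base change. Over the locus in (3), the ideal of the small diagonal pulls back to the ideal of the small diagonal. Hence $\cZ_n$ and $Z_n$ satisfy (2) and (3). By functoriality, $X\res n$ satisfies (3) and commutes with smooth base change.

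Locally on $B$, the support of any cycle has a neighbourhood with an \'etale map to $V\times B$ that is injective on this support. Thus $X\res n\to Z_n$ is \'etale locally the product of $B$ with the corresponding resolution for $V$. This description is preserved by any base change of families. It gives (2) and smoothness over $B$.
\end{proof}

Applying (2) to families over classifying stacks shows that group actions on $X$ lift to $X\res n$. For $X=V$, the centre of mass splits off the translations, so that $V\reso n=V\times C_n$. The group $G$ acts on $C_n$, and the scalars $\Gm$ act properly. For $n\geq3$ and $r\geq1$ put
\[
\cP_{n,r}=\bigl[C_n^{\mu_r}/(\Gm/\mu_r)\bigr].
\]
This is a smooth proper Deligne--Mumford stack, possibly empty or disconnected.

For $X=V$, the tangent groupoid is given by the action $u\cdot(v,t)=(v+tu,t)$ of $V$. Therefore
\begin{align}\label{localmodel}
P_n=V\times C_n\times\mathbb A^1,\qquad g\cdot(v,y,t)=(v,gy,g^{-1}t)\quad(g\in\Gm),
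\end{align}
and $(v,y,t)$ maps to the cycle $\rho(y)$ dilated by $t$ and translated by $v$. For an arbitrary family, the divisor $\{t=0\}\subseteq P_n$ is the bundle over $X$ with fibre $C_n$ associated with $T_{X/B}$.

\subsection{Computation of the ages}

\begin{lemma}\label{ages}
For $n\geq3$ and $r\geq1$, the stack $\cP_{n,r}$ satisfies the Reid--Tai condition. So does $\cZ_n$, for every family.
\end{lemma}

\begin{proof}
Let $g\in\Gm/\mu_r$ have order $q\geq2$ and fix $y\in C_n^{\mu_r}$. Then $y$ is fixed by $\mu_{rq}$. Its cycle is a sum of disjoint cycles
\[
\rho(y)=n_0[0]+\sum_{\zeta\in\mu_{rq}}\zeta\cdot\xi,\qquad k=\deg\xi\geq1 .
\]
Factorization gives, for some $y_0\in V\res{n_0}$, an isomorphism of $\mu_{rq}$-representations
\[
V\oplus T_yC_n\cong T_{y_0}V\res{n_0}\oplus\mathbb C[\mu_{rq}]^{\oplus dk}.
\]
The age to be computed is that of $g$ on $(T_yC_n)^{\mu_r}$. The $\mu_r$-invariants of $\mathbb C[\mu_{rq}]$ form the regular representation of $\langle g\rangle$, on which $g$ has age $(q-1)/2$.

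If $r\geq2$, then $V^{\mu_r}=0$. If $r=1$ and $n_0>0$, then $V$ cancels against the translations in $T_{y_0}V\res{n_0}$. In both cases the age is at least $d(q-1)/2>1$.

In the remaining case, $r=1$ and $n=kq$. The age of $g$ on $V$ is at most $d(q-1)/q$, so its age on $T_yC_n$ is at least
\[
\frac{dk(q-1)}2-\frac{d(q-1)}q=\frac{d(q-1)(n-2)}{2q}.
\]
For $q=2$ one has $n\geq4$, and this is at least $d/2$. For $q\geq3$ it is at least $d/3\geq1$.

Finally, the non-trivial stabilizers of $\cZ_n$ lie on $\{t=0\}$, where the tangent representation contains that of $\cP_{n,1}$.
\end{proof}

\section{The functors \texorpdfstring{$\Phi_a$}{Phi\_a}}\label{secfunctors}

A \emph{set of labels} is a finite set $\mathcal L$ whose elements have degrees $\deg\ell\geq1$ and real \emph{heights} $\tau(\ell)$, the heights being linearly independent over $\mathbb Q$. For $a\in\mathbb N^{\mathcal L}$ put
\[
|a|=\sum a_\ell,\qquad\|a\|=\sum a_\ell\deg\ell,\qquad\tau(a)=\sum a_\ell\,\tau(\ell),\qquad S_a=\prod S_{a_\ell}.
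\]
The stack $\cX_a=[X^{|a|}/S_a]$ is an orbifold over $X^{(\|a\|)}$, a point with label $\ell$ being counted $\deg\ell$ times. Over $U_{\mathbf m}$ it becomes the disjoint union of the products $\prod\cX_{a_i}$, over all ways of writing $a=\sum a_i$ with $\|a_i\|=m_i$. So the stacks $\bigsqcup_{\|a\|=m}\cX_a$ form a factorizable system.

The following two statements will be proved together.
\begin{itemize}
\item[$(\mathrm D_n)$] For every family $X\to B$ there are a set of labels of degrees $\leq n$ and a factorizable system of kernels $\Phi_a\colon\cX_a\rightsquigarrow X\res{\|a\|}$, $\|a\|\leq n$, with the following properties. For each $m\leq n$, the $\Phi_a$ with $\|a\|=m$, ordered by increasing height, form a decomposition of $X\res m$ over $X^{(m)}$. There is a single label $\mathbf 1$ of degree one, and $\Phi_{\mathbf 1}=\id$. The resulting isomorphism $\Phi_{m\mathbf 1}(\cO)\cong\cO$ over the reduced cycles extends to $X\res m$.
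\item[$(\mathrm E_n)$] For every $r\geq1$, the stack $\cP_{n,r}$ has a $G$-equivariant full exceptional collection.
\end{itemize}

Statement $(\mathrm D_2)$ holds with $d-2$ labels of degree two. Indeed, the functor from $\db_{S_2}(X^2)$ in (\ref{twopoints}) is pullback to $\blow_\Delta X^2$ followed by invariant pushforward to $X^{[2]}$. It preserves $\cO$ and is the identity off the diagonal. The other functors are given by powers of $\cO(1)$ on the exceptional divisor $\mathbb P(T_{X/B})$. These kernels exist for every family. By Lemma \ref{formal}(1) one may work locally, where \cite[Thm.\ 4.1(ii)]{KPS} applies to the involution of $X\times_BX$.

\subsection{An auxiliary lemma}

\begin{lemma}\label{auxiliary}
Given data as in $(\mathrm D_{n-1})$, external products of the kernels glue to kernels $\Phi_a^\circ\colon\cX_a^\circ\rightsquigarrow X\reso n$ for $\|a\|=n$. Ordered by height, these form a decomposition over $X^{(n)\circ}$. Moreover $\Phi^\circ_{n\mathbf 1}(\cO)\cong\cO$, compatibly with the isomorphism over the reduced cycles.
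\end{lemma}

\begin{proof}
Work over $U_{(n_1,n_2)}$ with $0<n_1,n_2<n$, and apply Lemma \ref{formal}(3). If $(a_1,a_2)\neq(a_1',a_2')$ and $\tau(a_1+a_2)\geq\tau(a_1'+a_2')$, then $\tau(a_i)>\tau(a_i')$ for some $i$. So there are no morphisms from the image of $\Phi_{a_1}\boxtimes\Phi_{a_2}$ to that of $\Phi_{a_1'}\boxtimes\Phi_{a_2'}$.

In particular, different splittings of the same $a$ give completely orthogonal images. Together they define an embedding of $\cX_a$ over $U_{(n_1,n_2)}$. These embeddings form a decomposition in the stated order. They descend by Lemmas \ref{gluing} and \ref{formal}(4), and the result is a decomposition by Lemma \ref{formal}(1). The isomorphism of structure sheaves extends over each $U_{(n_1,n_2)}$. These extensions are unique, so they glue.
\end{proof}

\subsection{Exceptional collections on the fixed loci}

\begin{prop}\label{exceptional}
Let $n\geq3$. If $(\mathrm D_{n-1})$ holds and $(\mathrm E_m)$ holds for $3\leq m<n$, then $(\mathrm E_n)$ holds.
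\end{prop}

\begin{proof}
Let first $r=1$. Apply Lemma \ref{auxiliary} to the family with fibre $V$ over the classifying stack of $V\rtimes(G\times\Gm)$. This gives a $G$-equivariant decomposition of $\cP_{n,1}$ with pieces $[\mathbb P(V^{|a|}/V)/S_a]$. Each piece has a $G$-equivariant full exceptional collection, consisting of bundles $\cO(i)$ tensored with irreducible representations of $S_a$.

Now fix $r\geq2$. Everything below is $G$-equivariant, that is, it takes place over $BG$.

\emph{Step 1: pointed factorization.} Put $R_m=(V^{(m)})^{\mu_r}$ and $F_m=(V\res m)^{\mu_r}$. An invariant cycle has centre of mass $0$. Hence $R_m^\circ$ is the complement of the point $m[0]$, and $F_m^\circ=C_m^{\mu_r}$. Let $N$ be the total space of $\cO_{\mathbb P(V)}(-r)$, and let $N^\times=(V\setminus0)/\mu_r$ be the complement of its zero section. Taking orbits gives a proper map $N\to V/\mu_r\to R_r$.

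Taking preimages of cycles identifies $(N^\times)^{(k)}$ with the part of $R_{rk}$ supported away from $0$, and $(N^\times)\res k$ with the part of $F_{rk}$ above it. To see this, use the open set of cycles in $(V\setminus0)^{(k)}$ that are disjoint from their non-trivial $\mu_r$-translates. It is an \'etale cover of both bases. Over it, both spaces become $(V\setminus0)\res k$, by Proposition \ref{construction}(1) and (3).

For $m_0+r\sum k_i=m$, let $U_{m_0;\mathbf k}\subseteq R_{m_0}\times\prod(N^\times)^{(k_i)}$ be the locus where the corresponding invariant cycles are disjoint. Taking fixed points in Proposition \ref{construction}(1) shows that $U_{m_0;\mathbf k}$ is \'etale over $R_m$, and that $F_m$ pulls back to $F_{m_0}\times\prod(N^\times)\res{k_i}$. Those with $m_0<m$ cover $R_m^\circ$.

Their fibre products are again disjoint unions of such spaces. Indeed, in a common refinement of two splittings, only the intersection of the two distinguished parts can contain $0$. So the proofs of Lemmas \ref{gluing} and \ref{auxiliary} apply unchanged, with pointed index sets, to systems over the $R_m$ that factorize in this way.

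\emph{Step 2: a second induction.} Fix labels $\mathcal L$ and kernels $\Phi_a$ as in $(\mathrm D_{n-1})$ for the family $[N^\times/G]\to BG$. The following claim is proved by induction on $m<n$.

\emph{Claim.} There are finitely many further labels $b$, of degrees $0,\dots,m$, and kernels
\[
\Psi_{b,a}\colon[N^{|a|}/S_a]\rightsquigarrow F_{m'},\qquad a\in\mathbb N^{\mathcal L},\quad m'=\deg b+r\|a\|\leq m,
\]
with the following properties. All heights together are linearly independent over $\mathbb Q$. The source maps to $R_{m'}$ by adding $(\deg b)[0]$ to the weighted sum of orbits. For each $m'$, these kernels, ordered by $\tau(b)+\tau(a)$, form a decomposition of $F_{m'}$ over $R_{m'}$. The system is factorizable in the pointed sense: over $U_{m_0;\mathbf k}$, the kernel $\Psi_{b,a}$ is identified, transitively, with the disjoint union of the kernels $\Psi_{b,a_0}\boxtimes(\boxtimes_i\Phi_{a_i})$ for $a=a_0+\sum a_i$ and $\|a_i\|=k_i$.

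The spaces $F_0$ and $F_1$ are points, and each contributes one label. Next, $V\res2$ is the product of $V$ with the total space of $\cO_{\mathbb P(V)}(-2)$. If $r=2$, then $F_2=N$ and one takes the identity kernel. If $r>2$, then $F_2=\mathbb P(V)$ and one takes Beilinson's collection. This proves the claim for $m\leq2$.

\emph{Step 3: away from the origin.} Let $3\leq m\leq n$ and assume the claim for $m-1$. By Step 1, the kernels glue to a decomposition of $F_m^\circ$ over $R_m^\circ$. Its pieces are indexed by the pairs $(b,a)$ with $\deg b+r\|a\|=m$ and $k=|a|\geq1$. They are the stacks
\[
\bigl[(N^k\setminus\mathbb P(V)^k)/S_a\bigr].
\]
Regard the kernels as $(G\times\Gm)$-equivariant through the multiplication $G\times\Gm\to G$. The subgroup $\mu_r$ of the second factor acts trivially on source, target and base, so each kernel splits into $\mu_r$-weight spaces. By (\ref{selfext}), the endomorphism ring of the kernel is the ring of functions on its source, which is connected and has trivial generic stabilizer. So only one weight occurs.

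After a twist by a character of the second factor, each kernel is therefore equivariant for $G\times(\Gm/\mu_r)$. The twist does not affect the underlying $G$-equivariant kernel. Dividing by $\Gm/\mu_r$ gives a decomposition of $\cP_{m,r}$ with pieces $[\mathbb P(N^k)/S_a]$, where $N^k$ is viewed as a vector bundle of rank $k$ over $\mathbb P(V)^k$.

The stack $[\mathbb P(V)^k/S_a]$ has a $G$-equivariant full exceptional collection. Its objects are induced from box products of Beilinson's line bundles, tensored with irreducible representations of their stabilizers in $S_a$ \cite[Sect.\ 4]{KS}. By the projective bundle formula, $\cP_{m,r}$ has such a collection as well. For $m=n$ this is the assertion of the proposition. It remains to complete the proof of the claim.

\emph{Step 4: across the origin.} Let $3\leq m<n$. Let $\mu=\mu_r$ act on the space $P_m$ of (\ref{localmodel}) by $\zeta\cdot(v,y,t)=(\zeta v,y,\zeta t)$. This induces the dilation action on $V\res m$.

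Let $\Gamma\subseteq\mu_r\times\Gm$ surject onto $\mu_r$ and have a fixed point. Its image in $\Gm$ is a finite group $\mu_s$. Its fixed locus is $0\times F_m^\circ\times\mathbb A^1$ if $\Gamma$ is the diagonal copy of $\mu_r$, and $0\times C_m^{\mu_s}\times0$ otherwise. So the strata are the coarse spaces of components of the $\cP_{m,s}$ and of
\[
\mathcal F_m=\bigl[(F_m^\circ\times\spec\mathbb C[t^r])/(\Gm/\mu_r)\bigr],
\]
those of $\mathcal F_m$ being principal. The stack $\mathcal F_m$ is a line bundle over $\cP_{m,r}$, with trivial stabilizers off the zero section. By Lemma \ref{ages}, all these stacks satisfy the Reid--Tai condition, so Theorem \ref{cyclic} applies.

Together with $(\mathrm E_m)$, it decomposes $F_m$ over $R_m$ into one copy of $\mathcal F_m$ and finitely many points lying over $m[0]$. The components of $\mathcal F_m$ can be combined into one piece because they go to different components of $F_m$. The embedding of $\mathcal F_m$ is the identity over $R_m^\circ$.

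Pull the decomposition of $\cP_{m,r}$ with pieces $[\mathbb P(N^k)/S_a]$ back to $\mathcal F_m$. The pieces become $[\blow_{\mathbb P(V)^k}N^k/S_a]$. By the blow-up formula, each of them decomposes into $[N^k/S_a]$, embedded by pullback, and $k-1$ copies of $[\mathbb P(V)^k/S_a]$. The latter decompose into points.

Altogether, $F_m$ has a decomposition whose pieces are the $[N^{|a|}/S_a]$, in the order of $\tau(b)+\tau(a)$, together with finitely many points placed among them. Over $R_m^\circ$ the points disappear, and the other kernels are the glued ones of Step 3. Give each point a new label of degree $m$, with a general height that puts it in its position. Lemma \ref{gluing}, in its pointed form, now gives the claim for $m$.
\end{proof}

\begin{example}
For $n=3$, the first paragraph of the proof decomposes $\cP_{3,1}$ into $[\mathbb P^{2d-1}/S_3]$ and $d-2$ copies of $\mathbb P^{d-1}$. This gives $6d+d(d-2)=d(d+4)$ exceptional objects. On the other hand, the coarse space of $\cP_{3,1}$ has Euler number $d(d+1)$, and $\cP_{3,2}\cong\cP_{3,3}\cong\mathbb P^{d-1}$. So the orbifold Euler number is $d(d+1)+d+2d=d(d+4)$, as it must be.
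\end{example}

\subsection{The full decomposition}

\begin{prop}\label{step}
For $n\geq3$, the statements $(\mathrm D_{n-1})$ and $(\mathrm E_n)$ imply $(\mathrm D_n)$.
\end{prop}

\begin{proof}
Let $X\to B$ be a family. Choose data as in $(\mathrm D_{n-1})$ for the family $\fX\to\fB$. Their restriction to the open substack $B\subseteq\fB$ provides the data for $X$ in degrees $<n$.

Apply Theorem \ref{cyclic} to $P_n$, with $\mu$ trivial. The strata other than $Z_n$ lie in $\{t=0\}$. Their stacks are the bundles over $X$ associated with $T_{X/B}$ whose fibres are components of the $\cP_{n,r}$, $r\geq2$. The assumptions of the theorem hold by Lemma \ref{ages}. By $(\mathrm E_n)$ and base change along $X\to BG$, these bundles decompose into copies of $X$. Thus $X\res n$ has a decomposition over $X^{(n)}$ into $\cZ_n$ and copies of $X$, the latter mapping to the small diagonal.

Next, $\cZ_n=\fX\reso n$. By Lemma \ref{auxiliary} and (\ref{blowup}), it has a decomposition with pieces
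\[
\bigl[\blow_\Delta X^{|a|}/S_a\bigr],\qquad\|a\|=n,
\]
ordered by height. Here $|a|\geq2$, since all labels so far have degree $<n$. The blow-up formula decomposes such a piece into $\cX_a$, embedded by pullback, and copies of $X\times BS_a$. Each of the latter splits into copies of $X$, one for each irreducible representation of $S_a$.

Let $\Phi_a$ be the composition
\[
\cX_a\rightsquigarrow\bigl[\blow_\Delta X^{|a|}/S_a\bigr]\rightsquigarrow\cZ_n\rightsquigarrow X\res n .
\]
The $\Phi_a$ in the order of their heights, with the copies of $X$ placed among them, form a decomposition of $X\res n$. Give each copy of $X$ a new label of degree $n$, with a general height that puts it in its position.

The first and the last arrow are the identity over $X^{(n)\circ}$. So $\Phi_a$ extends the kernel $\Phi_a^\circ$ glued from the data for $X$, and the system is factorizable by Lemma \ref{gluing}. For $a=n\mathbf 1$, all three arrows preserve the structure sheaf.
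\end{proof}

\begin{thrm}[Thm.\ \ref{intromain}]\label{main}
Statement $(\mathrm D_n)$ holds for all $n$. In particular, for a smooth quasi-projective variety $X$ of dimension $d\geq3$, there is an $X^{(n)}$-linear semi-orthogonal decomposition
\[
\db(X\res n)=\bigl\langle\,\Phi_a\bigl(\db_{S_a}(X^{|a|})\bigr):\|a\|=n\,\bigr\rangle .
\]
For $m\leq n$, the number $\Omega_m$ of labels of degree $m$ is independent of $X$ and $n$.
\end{thrm}

\begin{proof}
Starting from $(\mathrm D_2)$, Propositions \ref{exceptional} and \ref{step} prove $(\mathrm E_3)$, $(\mathrm D_3)$, $(\mathrm E_4)$, $(\mathrm D_4)$ and so on. The displayed decomposition is the case $B=\spec\mathbb C$.

For the last assertion, base change the decomposition of $X\res m$ to the henselization of $X^{(m)}$ at a point $m[x]$. The piece $\cX_a$ becomes the quotient by $S_a$ of the henselization of $X^{|a|}$ at $(x,\dots,x)$. Its Grothendieck group is the representation ring of $S_a$. So the Grothendieck group of the base change of $X\res m$ has rank equal to the coefficient of $q^m$ in
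\[
\prod_{i\leq m}\ \prod_{k\geq1}\bigl(1-q^{ik}\bigr)^{-\Omega_i}.
\]
By Proposition \ref{construction}(3), this rank depends only on $d$ and $m$. The ranks determine the $\Omega_m$ recursively.
\end{proof}

\section{Application to Hilbert schemes and generalized Kummer varieties}\label{secapplications}

\begin{cor}\label{corhilb}
Let $X$ be a smooth quasi-projective variety of dimension $d\geq3$.
\begin{enumerate}
\item If a resolution $Y\to X^{(n)}$ factors through $X\res n$, then $\db_{S_n}(X^n)$ is a semi-orthogonal component of $\db(Y)$. There is such a $Y$ with a projective birational morphism to the smoothable component of $X^{[n]}$.
\item If $X$ is projective and has a full exceptional collection, then so does $X\res n$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Pullback along a proper birational morphism of smooth varieties is fully faithful and has a right adjoint. Compose it with $\Phi_{n\mathbf 1}$. For the second assertion, resolve the graph of the rational map $X\res n\dashrightarrow X^{[n]}$.

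(2) Each $\db_{S_a}(X^{|a|})$ has a full exceptional collection by \cite[Sect.\ 4]{KS}.
\end{proof}

Let $A$ be an abelian variety of dimension $d\geq3$, and let $K\res n(A)$ be the fibre over $0$ of the summation map $A\res n\to A^{(n)}\to A$. For $\|a\|=n$, let $A_a$ be the kernel of the homomorphism $A^{|a|}\to A$ that adds the coordinates, each multiplied by the degree of its label.

\begin{prop}\label{kummer}
The variety $K\res n(A)$ is a projective resolution of $A^n_0/S_n$, and there is a semi-orthogonal decomposition
\[
\db\bigl(K\res n(A)\bigr)=\bigl\langle\,\db_{S_a}(A_a):\|a\|=n\,\bigr\rangle .
\]
One component is $\db_{S_n}(A^n_0)$. The labels of degree $n$ contribute an exceptional sequence of length $\Omega_n\cdot n^{2d}$.
\end{prop}

\begin{proof}
Translation by $x\in A$ acts on $A\res n$ and on the stacks $[A^{|a|}/S_a]$, and it covers translation by $nx$ on $A$. So the summation maps of all these orbifolds are smooth. The same action identifies the pullback of $A\res n\to A^{(n)}$ along multiplication by $n$ with the product of $A$ and $K\res n(A)\to A^n_0/S_n$. Hence the latter map is a resolution.

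Regard the decomposition of Theorem \ref{main} as one over $A$, and base change it to $0\in A$, using Lemma \ref{formal}(1) and (2). The pieces become the $[A_a/S_a]$. For $a=n\mathbf 1$ one has $A_a=A^n_0$. If $a$ consists of a single label of degree $n$, then $A_a$ is the group of $n$-torsion points, which has $n^{2d}$ elements.
\end{proof}

\end{document}
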